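# Artin–Verdier duality for Selmer K-theory and the fiber of the cyclotomic trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blumberg and Mandell lifted Tate–Poitou duality to the $K(1)$-local K-theory of number rings with an odd prime $p$ inverted. We prove a duality that neither inverts $p$ nor localizes at $K(1)$: at every prime, the Selmer K-theory of every regular scheme proper over $\mathbb Z$ is Anderson self-dual up to a shift. The main step is a duality for topological cyclic homology of regular proper $\mathbb Z_p$-schemes with arbitrary reduction. We also extend the $K(1)$-local duality to singular and non-proper schemes. This identifies the fiber of the cyclotomic trace of every proper $\mathbb Z$-scheme in high degrees.

## 1. Introduction

Fix a prime $p$, possibly $2$. The spectra $K$, $G$, $THH$, $TC$, $TP$ are $p$-completed, and $G$ is the K-theory of coherent sheaves. Put $L=L_{K(1)}K$ and $LG=L_{K(1)}G$. Let $M^\vee$ be the Brown–Comenetz dual of $M$, with $\pi_iM^\vee=\operatorname{Hom}(\pi_{-i}M,\mathbb Z/p^\infty)$. The shifted Anderson dual is
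$$\mathbb DM=\Sigma^{-1}(M/p^\infty)^\vee=\Sigma^{-1}I_{\mathbb Z_p}M=\operatorname{Hom}(M,\mathbb I),\qquad \mathbb I=\mathbb D\mathbb S .$$
Call a pairing $A\otimes B\to\mathbb I$ *left perfect* if $A\to\mathbb DB$ is an equivalence mod $p$. Call it *perfect* if, in addition, $A/p$ (equivalently $B/p$) has finite homotopy groups. In that case $B\to\mathbb DA$ is also an equivalence mod $p$.

Put
$$E(X)=L(X)\times_{L_{K(1)}TC(X)}TC(X),\qquad N(X)=\operatorname{fib}\big(TC(X)\to L_{K(1)}TC(X)\big).$$
The spectrum $E$ is the $p$-completion of Clausen's Selmer K-theory $K^{\rm Sel}$ [Cl], and $K^{\rm Sel}$ agrees with étale K-theory in degrees $\ge-1$ [CM]. If $p\mid m$ and $X$ is proper over $S=\operatorname{Spec}\mathbb Z[1/m]$, put
$$L_c(X)=\operatorname{fib}\Big(L(X)\to\prod_{\ell\mid m}L(X_{\mathbb Q_\ell})\Big).$$

### Previous results

* Blumberg and Mandell [BM] proved $L_c(X)\simeq\mathbb DL(X)$ for $X=\operatorname{Spec}\mathcal O_F[1/p]$, with $F$ a number field and $p$ odd.
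* Cho [Cho] extended this to $p=2$.
* Braunling [Br] extended it, for odd $p$, to schemes smooth and proper over a ring of $S$-integers containing $1/p$. He lists the non-proper case, the regular flat case and $p=2$ as further problems.

These theorems are $K(1)$-local and do not see the fiber over $p$. Dualities that do see it are known in cohomology. Besides Artin–Verdier duality, there are the theorems of Milne [Mi1] over finite fields and of Sato [Sa] for semistable reduction. There are also the syntomic duality of Bhatt–Lurie for $\mathbb Z_p$ [Bh] and Tang's prismatic Poincaré duality in the smooth proper case [Ta].

### New results

In §3 we construct a map $\tau:E(\mathbb Z)\to\mathbb I$. It induces maps $N(\mathbb Z_p)\to\mathbb I$ and $L_c(S)\to\mathbb I$.

**Theorem A.** Let $f:X\to\operatorname{Spec}\mathbb Z$ be proper with $X$ regular. For every prime $p$, the pairing
$$E(X)\otimes E(X)\to E(X)\xrightarrow{f_*}E(\mathbb Z)\xrightarrow{\tau}\mathbb I$$
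is perfect. In particular, for all $n\ge1$ and $i\in\mathbb Z$, the groups $\pi_i(K^{\rm Sel}(X)/n)$ and $\pi_{-1-i}(K^{\rm Sel}(X)/n)$ are finite and Pontryagin dual.

Theorem A is obtained by gluing the next two theorems.

**Theorem B.** Let $f:X\to\operatorname{Spec}\mathbb Z_p$ be proper with $X$ regular. The pairing
$$TC(X)\otimes N(X)\to N(X)\xrightarrow{f_*}N(\mathbb Z_p)\to\mathbb I$$
is perfect. Hence there is a fiber sequence $\mathbb DTC(X)\to TC(X)\to L(X[1/p])$.

**Theorem C.** Let $f:X\to S$ be any proper morphism. The pairing $LG(X)\otimes L_c(X)\to L_c(S)\to\mathbb I$ induced by $(\mathcal G,\mathcal P)\mapsto Rf_*(\mathcal G\otimes\mathcal P)$ is perfect. For $Z\subset X$ closed, it induces a perfect pairing between $LG(X\setminus Z)$ and $\operatorname{fib}(L_c(X)\to L_c(Z))$.

By Nagata compactification, the last statement covers every separated $S$-scheme of finite type. The case $X=\operatorname{Spec}\mathcal O_F[1/p]$ is the duality of [BM] and [Cho].

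**Corollary D.** For every proper $\mathbb Z$-scheme $X$ there is a canonical map
$$\operatorname{fib}\big(K(X)\to TC(X)\big)\longrightarrow\Sigma^{-1}I_{\mathbb Z_p}L_{K(1)}G(X).$$
It is a $K(1)$-localization, and it is an isomorphism on $\pi_i$ for $i\ge\max(2,\dim X+1)$.

Regularity cannot be dropped from Theorem A. For the dual numbers over $\mathbb F_p$, the spectrum $E/p=TC/p$ is bounded below but not above.

**Method.** We show that the fiber of the cyclotomic Frobenius on $THH(X)$ is dual to $THH(X)$, using Grothendieck duality and a computation at closed points. This is why no hypothesis on the reduction is needed. Gorenstein duality for $THH$ of local rings goes back to Greenlees [Gr]. The idea of seeking self-duality modulo $(p,v_1)$ comes from Rognes [Ro2] and Bhatt–Lurie [Bh]. Clausen [Cl] already used dualizing objects for $TC(\mathbb Z)$ to construct Artin maps. Step 1 of §6 follows the descent argument of [BM] and [Br].

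## 2. Three formal lemmas

A *trace* on $M$ is a map $M\to\mathbb I$. Up to homotopy it is a homomorphism $h(M)\to\mathbb Z/p^\infty$, where
$$h(M)=\pi_{-1}(M/p^\infty).$$
Note that $(\mathbb DM)/p^r\simeq\Sigma^{-1}(M/p^r)^\vee$.

**Lemma 2.1.** Let $A^\bullet\otimes B^\bullet\to C^\bullet$ be a pairing of decreasing filtrations on spectra $A,B,C$. Suppose that in each degree the homotopy groups of $A^a$ and $B^a$ vanish for $a\gg0$, and those of $A/A^a$ and $B/B^a$ vanish for $a\ll0$. Let $I$ be a shift of $\mathbb S^\vee$, and let $C/C^{d+1}\to I$ be a map. If all the induced maps $\operatorname{gr}^aA\to\operatorname{Hom}(\operatorname{gr}^{d-a}B,I)$ are equivalences, so is $A\to\operatorname{Hom}(B,I)$.

*Proof.* The pairing gives a filtered map $A^a\to\operatorname{Hom}(B/B^{d+1-a},I)$. It is an equivalence on graded pieces, and both filtrations are finite in each degree. ∎

**Lemma 2.2.** Let $R=A\times_CB$ be a pullback of $E_\infty$-rings. Put $J=\operatorname{fib}(A\to C)$, an $A$-module, and $J'=\operatorname{fib}(B\to C)$, a $B$-module. Both map to $R$. Let $V,V'$ be spectra, and fix a trace on $R\otimes V\otimes V'$. If the induced pairings of $A\otimes V$ with $J\otimes V'$ and of $J'\otimes V$ with $B\otimes V'$ are left perfect, so is the pairing of $R\otimes V$ with $R\otimes V'$.

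*Proof.* Suppress $V,V'$ and compare the fiber sequences
$$\begin{array}{ccccccc}
J'&\to&R&\to&A&\to&\Sigma J'\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
\mathbb DB&\to&\mathbb DR&\to&\mathbb DJ&\to&\Sigma\mathbb DB .
\end{array}$$
The first two squares commute because $J'\to R$ and $J\to R$ are $R$-linear. The map $C\to\Sigma J$ is $A$-linear and $C\to\Sigma J'$ is $B$-linear. So both composites in the third square are, up to sign, adjoint to $A\otimes B\to C\to\Sigma R\to\Sigma\mathbb I$, where the middle map is the Mayer–Vietoris boundary. Apply the five lemma mod $p$. ∎

Let $\mathbb T$ be the circle group. We use the norm sequence $\Sigma P_{h\mathbb T}\to P^{h\mathbb T}\to P^{t\mathbb T}$ and its multiplicative structure [NS, §I.4].

**Lemma 2.3.** Let $P,Q$ be spectra with $\mathbb T$-action, with $P$ bounded below. Fix a trace on $\Sigma(P\otimes Q)_{h\mathbb T}$ whose underlying pairing $P\otimes\Sigma Q\to\mathbb I$ is perfect. Then the maps
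$$P^{h\mathbb T}\otimes\Sigma Q_{h\mathbb T}\to\Sigma(P\otimes Q)_{h\mathbb T},\qquad
P^{t\mathbb T}\otimes\Sigma^{-1}Q^{t\mathbb T}\to\Sigma^{-1}(P\otimes Q)^{t\mathbb T}\xrightarrow{\partial}\Sigma(P\otimes Q)_{h\mathbb T}$$
give left perfect pairings.

*Proof.* The mod $p$ equivalences $P\to\mathbb D\Sigma Q$ and $Q\to\mathbb D\Sigma P$ are equivariant. Taking homotopy fixed points proves the first claim, and shows that $Q^{h\mathbb T}\to\mathbb D(\Sigma P_{h\mathbb T})$ is a mod $p$ equivalence. Since $P$ is bounded below, $P_{h\mathbb T}/p$ has finite homotopy groups. So $\Sigma P_{h\mathbb T}\to\mathbb D(Q^{h\mathbb T})$ is a mod $p$ equivalence too.

Now compare the norm sequence of $P$ with
$$\mathbb D(Q^{h\mathbb T})\to\mathbb D(\Sigma Q_{h\mathbb T})\to\mathbb D(\Sigma^{-1}Q^{t\mathbb T}).$$
The three squares commute up to sign. They express the identities
$$\mathrm{Nm}(x)\,y=x\,\mathrm{Nm}(y),\qquad\partial(\mathrm{can}(x)\,z)=\pm x\,\partial z,\qquad\partial(z\,\mathrm{can}(y))=(\partial z)\,y,$$
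which hold because $\mathrm{can}:(-)^{h\mathbb T}\to(-)^{t\mathbb T}$ is lax monoidal with fiber the norm. Apply the five lemma. ∎

## 3. The trace

We use the following results.

**(K1)** Let $Y$ be noetherian and finite-dimensional, with residue fields of bounded $p$-cohomological dimension. Every $L_1$-local localizing invariant is an étale hypersheaf on $Y$, and with mod $p^r$ coefficients it has a convergent descent spectral sequence. If $p$ is invertible on $Y$, the homotopy sheaves of $L/p^r$, for $1\le r\le\infty$, are $\mathbb Z/p^r(n)$ in degree $2n$ and zero in odd degrees, compatibly with products [Th], [CM].

**(K2)** $L(Y)\simeq L(Y[1/p])$ for quasi-compact quasi-separated $Y$ [BCM].

**(K3)** $TC/p$ commutes with filtered colimits of rings. On strictly henselian local rings of residue characteristic $p$, it agrees with connective K-theory mod $p$ [CMM].

**Lemma 3.1.** For $X$ proper over $\mathbb Z_p$, the maps $L(X[1/p])\leftarrow L(X)\to L_{K(1)}TC(X)$ are equivalences.

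*Proof* (compare [GH]). The first is (K2). By (K1) and (K3), the fiber of the second, mod $p$, is the global sections of a hypersheaf whose homotopy sheaves are torsion and vanish on the special fiber. By proper base change these sheaves have no cohomology on $X$. ∎

Since $TC(\mathbb Z)\simeq TC(\mathbb Z_p)$, we get $E(\mathbb Z)=L(\mathbb Z[1/p])\times_{L(\mathbb Q_p)}TC(\mathbb Z_p)$. For a finite extension $F/\mathbb Q_p$, let $\mathrm{Br}_p(F)=H^2(F,\mathbb Z/p^\infty(1))$. By (K1) this is the kernel of the rank map $\pi_0(L(F)/p^\infty)\to\mathbb Z/p^\infty$.

**Lemma 3.2.** There is a trace $\tau$ on $E(\mathbb Z)$ whose composite with the Mayer–Vietoris boundary $\mathrm{Br}_p(\mathbb Q_p)\to h(E(\mathbb Z))$ is the Hasse invariant.

*Proof.* Since $\mathbb Z/p^\infty$ is an injective group, it suffices to show that this boundary is injective. This follows if $\pi_0(TC(\mathbb Z_p)/p^\infty)$ and $\pi_0(L(\mathbb Z[1/p])/p^\infty)$ both equal $\mathbb Z/p^\infty\cdot1$, because their images then meet the kernel of the rank map trivially.

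For the first group, $\pi_0TC(\mathbb Z_p)=\mathbb Z_p\cdot1$ and $\pi_{-1}TC(\mathbb Z_p)\cong\mathbb Z_p$ by [HM]. For the second group with $p$ odd, use (K1) and $H^2(\mathbb Z[1/p],\mathbb Z/p^\infty(1))=0$. For $p=2$, the computation of the $2$-adic K-theory of $\mathbb Z$ [RW] gives a fiber sequence $L(\mathbb Z[1/2])\to KO^\wedge_2\to KU^\wedge_2$ whose first map is a ring map. Since $\pi_1(KU/2^\infty)=0$, the group injects into $\pi_0(KO/2^\infty)=\mathbb Z/2^\infty\cdot1$. ∎

Fix such a $\tau$. It is in fact unique (Remark 7.1). It restricts to the fibers $N(\mathbb Z_p)$ and $L_c(\mathbb Z[1/p])$ of the two projections from $E(\mathbb Z)$. For general $m$, localization and dévissage give a map
$$L_c(S)\simeq\operatorname{fib}\Big(L(\mathbb Z[1/p])\to L(\mathbb Q_p)\times\prod_{\ell\mid m,\ \ell\ne p}L(\mathbb Z_\ell)\Big)\longrightarrow L_c(\mathbb Z[1/p]).$$
So $L_c(S)$ has a trace, which again restricts to the invariant on $\mathrm{Br}_p(\mathbb Q_p)$.

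The bases $\mathbb Z$, $\mathbb Z_p$ and $S$ are regular, so proper pushforward to them preserves perfect complexes. Composing with $f_*$ gives traces on $E(X)$, $N(X)$ and $L_c(X)$ respectively. We denote each by $\tau_X$.

**Lemma 3.3.** For an extension $k'/k$ of finite fields, the transfer $h(E(k'))\to h(E(k))$ is an isomorphism. For a finite extension $F/\mathbb Q_p$, the transfer maps $\mathrm{Br}_p(F)$ isomorphically onto $\mathrm{Br}_p(\mathbb Q_p)$.

*Proof.* We have $E(k)=TC(k)$ in characteristic $p$ and $E(k)=L(k)$ otherwise. In both cases $h(E(k))=H^1(k,\mathbb Z/p^\infty)$. Identify all the groups with $\mathbb Z/p^\infty$, by evaluation at Frobenius or by the invariant. For an extension of degree $n$, restriction is multiplication by $n$, which is surjective. Restriction followed by transfer is also multiplication by $n$, by the projection formula. So the transfer is the identity. ∎

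**Lemma 3.4.** For $k$ finite of characteristic $p$, the map $\tau_k:h(TC(k))\to\mathbb Z/p^\infty$ is an isomorphism.

*Proof.* By Lemma 3.3 we may take $k=\mathbb F_p$. The cyclotomic trace maps the fiber sequence $K(\mathbb F_p)\to K(\mathbb Z_p)\to K(\mathbb Q_p)$ to $N(\mathbb Z_p)\to TC(\mathbb Z_p)\to L(\mathbb Q_p)$. Since $K(\mathbb F_p)$ is $K(1)$-acyclic, the map on fibers is the unique lift of $K(\mathbb F_p)\to TC(\mathbb Z_p)$. It therefore factors through $i_*:TC(\mathbb F_p)=N(\mathbb F_p)\to N(\mathbb Z_p)$. Hence $i_*(1)=\pm\partial[p]$, where $[p]\in\pi_1L(\mathbb Q_p)$.

Let $\chi\in h(TC(\mathbb Z_p))\cong h(TC(\mathbb F_p))=H^1(\mathbb F_p,\mathbb Z/p^\infty)$. By naturality of Galois descent along unramified extensions, $\chi$ maps to the corresponding unramified character in $h(L(\mathbb Q_p))=H^1(\mathbb Q_p,\mathbb Z/p^\infty)$. The maps $i_*$ and $\partial$ are $TC(\mathbb Z_p)$-linear, so $i_*(\chi)=\pm\partial(\chi\cup[p])$. The invariant of $\chi\cup[p]$ is $\pm\chi(\mathrm{Frob})$ [Se, XIV §1]. ∎

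## 4. Duality for THH

### 4.1. Inputs

Let $\varphi:THH\to THH^{tC_p}$ be the cyclotomic Frobenius, and let $\Phi$ be its fiber. We regard $THH(A)$ non-equivariantly as an $E_\infty$-$A$-algebra, and $THH(A)^{tC_p}$ as a $THH(A)$-algebra through $\varphi$. An overline denotes the derived tensor product $-\otimes_{\mathbb Z}\mathbb F_p$.

**(H1)** For a perfect field $k$ of characteristic $p$, we have $\pi_*THH(k)=k[\sigma]$ with $|\sigma|=2$, and $\varphi$ is the localization inverting $\sigma$. Thus $\pi_*\overline{THH(k)}=k[\sigma]\otimes\Lambda(\eta)$ with $|\eta|=1$. There is a class $\mu\in\pi_{2p}\overline{THH(\mathbb Z)}$ mapping to $\sigma^p$. See [BöM], [NS], [BMS] for these computations, which begin with Bökstedt's.

**(H2)** $\varphi(\mu)$ is a unit in $\overline{THH(\mathbb Z)^{tC_p}}$ [BöM], [Ro1].

Here is a proof of (H2) for all $p$. By flat descent [BMS, §3] it suffices to treat $\mathcal O=\mathcal O_{\mathbb C_p}$ in place of $\mathbb Z$. Then the homotopy ring is a Laurent polynomial ring over a copy of $\mathcal O/p$ [BMS, §6], so every homogeneous element is a unit or nilpotent. By (H1) for the residue field, $\varphi(\mu)$ is not nilpotent.

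**(H3)** If $A$ is regular and of finite type over $\mathbb Z_p$, then $\Phi(A)/p$ is bounded above.

This is proved in [Ma, Cor. 5.3] for $p$-torsion-free excellent regular rings with $A/p$ finite over its $p$-th powers, and in [He, Prop. 6.6] for smooth $\mathbb F_p$-algebras. Our $A$ is a product of rings of these two kinds.

**(H4)** If $V$ is a finite $p$-local spectrum of type $2$, then $V\otimes(THH(\mathbb Z)^{tC_p})^{t\mathbb T}=0$.

This is the height zero case of results of Hahn and Wilson [HW], and we recall the deduction. For $Y=THH(\mathbb Z)\otimes V$, they show that $TR(Y)$ has finitely many nonzero homotopy groups. The equivariant cofiber sequence $TR(Y)_{hC_p}\to TR(Y)\to Y$ of [AN] and the Tate orbit lemma [NS] give $Y^{tC_p}\simeq TR(Y)^{tC_p}$. So $Y^{tC_p}$ is a finite extension of equivariant modules over $\mathbb F_p^{tC_p}$. Finally, $(\mathbb F_p^{tC_p})^{t\mathbb T}=0$.

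### 4.2. The duality statement

For the rest of §4 and in §5, $X$ is regular and proper over $\mathbb Z_p$. Put $M=THH(X)$ and $\Phi=\Phi(X)$. By Zariski descent and (H3), $M$ is bounded below and $\Phi/p$ is bounded above.

By [NS], $TC(X)$ is the pullback of the $E_\infty$-ring maps
$$M^{h\mathbb T}\xrightarrow{(\varphi,\mathrm{can})}TP\times TP\xleftarrow{\ \Delta\ }TP,\qquad TP=(M^{t\mathbb T})^\wedge_p\simeq(M^{tC_p})^{h\mathbb T}.\tag{1}$$
Let $J=\operatorname{fib}(\varphi,\mathrm{can})$. Taking the fiber of $\varphi$ first gives a map of fiber sequences of $M^{h\mathbb T}$-modules
$$\begin{array}{ccccc}
\Sigma\Phi_{h\mathbb T}&\to&\Phi^{h\mathbb T}&\to&\Phi^{t\mathbb T}\\
\downarrow&&\|&&\downarrow\\
J&\to&\Phi^{h\mathbb T}&\xrightarrow{\mathrm{can}}&TP .
\end{array}\tag{2}$$
The right vertical map is $M^{t\mathbb T}$-linear. Mod $p$, its cofiber is $(M^{tC_p})^{t\mathbb T}$.

Since $\Phi/p$ is bounded above, $\Phi$ and $\Phi_{h\mathbb T}$ are $K(1)$-acyclic. So $\Sigma\Phi_{h\mathbb T}\to J\to TC(X)$ lifts uniquely to $N(X)$. We obtain a trace
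$$\epsilon_X:\Sigma\Phi_{h\mathbb T}\to N(X)\xrightarrow{\tau_X}\mathbb I .$$
The first map is natural in the cyclotomic spectrum $M$. Hence $\epsilon_X\circ i_*=\epsilon_k$ for every closed point $i:\operatorname{Spec}k\to X$.

**Proposition 4.1.** The pairing $M\otimes\Sigma\Phi\to\Sigma\Phi\to\Sigma\Phi_{h\mathbb T}\xrightarrow{\epsilon_X}\mathbb I$ is perfect.

The pairing corresponds to an $M$-linear map $\Phi/p^\infty\to\Sigma^{-2}M^\vee$. Applying $\operatorname{Hom}_{\mathbb Z}(\mathbb F_p,-)$ gives the $\overline M$-linear map
$$\overline\Phi\to\Sigma^{-2}\overline M^\vee\tag{3}$$
determined by the character
$$e_X:\pi_{-2}\overline\Phi\to\pi_{-2}(\Phi/p^\infty)=h(\Sigma\Phi)\xrightarrow{\epsilon_X}\mathbb Z/p^\infty .$$
We must show that (3) is an equivalence and that $\overline M$ has finite homotopy groups. We need two lemmas. For a module $P$ over $\overline{THH(\mathbb Z)}$, put $\Gamma_\mu P=\operatorname{fib}(P\to P[\mu^{-1}])$.

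**Lemma 4.2.** Let $(A,\mathfrak m,k)$ be a regular local ring of dimension $d$, with $k$ finite of characteristic $p$. Put $B=\overline{THH(A)}\otimes_Ak$. Then:

1. $B/\mu$ has finitely many nonzero homotopy groups.
2. $\Gamma_\mu B$ is concentrated in degrees $\le d-2$.
3. Every nonzero character $\pi_{d-2}\Gamma_\mu B\to\mathbb Z/p^\infty$ induces an equivalence $\Gamma_\mu B\to\Sigma^{d-2}B^\vee$.

*Proof.* With unadorned tensor products taken over $\mathbb S$, we have
$$A\otimes_{A\otimes A}k\simeq(k\otimes_Ak)\otimes_{k\otimes k}k .$$
Since $A$ is regular, $\pi_*(k\otimes_Ak)=\Lambda^*(\mathfrak m/\mathfrak m^2)$. The Whitehead tower of $k\otimes_Ak$ therefore gives a multiplicative filtration $B^\bullet$ of $B=B^0$, with $B^{d+1}=0$ and
$$\pi_*\operatorname{gr}B=\Lambda^*(\mathfrak m/\mathfrak m^2)\otimes_kk[\sigma]\otimes\Lambda(\eta).$$
Here $\Lambda^j(\mathfrak m/\mathfrak m^2)$ has degree $j$ and filtration $j$. By (H1), $\mu$ acts on this ring as $\sigma^p$. This proves the first claim, and gives
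$$\pi_*\Gamma_\mu\operatorname{gr}B=\Sigma^{-1}\,\Lambda^*(\mathfrak m/\mathfrak m^2)\otimes_k\big(k[\sigma^{\pm1}]/k[\sigma]\big)\otimes\Lambda(\eta).$$
So $\Gamma_\mu\operatorname{gr}^jB$ lies in degrees $\le j-2$. This proves the second claim, and shows that
$$\pi_{d-2}\Gamma_\mu B=\pi_{d-2}\Gamma_\mu\operatorname{gr}^dB=\Lambda^d(\mathfrak m/\mathfrak m^2)\cdot\sigma^{-1}\eta\cong k .$$
By the displayed formulas, multiplication pairs $\pi_*\Gamma_\mu\operatorname{gr}^jB$ and $\pi_*\operatorname{gr}^{d-j}B$ perfectly into this line. A perfect $k$-bilinear pairing followed by a nonzero additive character of $k$ is a Pontryagin duality. Lemma 2.1 gives the third claim. ∎

**Lemma 4.3.** For $k$ finite of characteristic $p$, the character $e_k$ is nonzero.

*Proof.* Take $X=\operatorname{Spec}k$. The ring $(M^{tC_p})^{t\mathbb T}$ is an algebra over $K(\mathbb F_p)=H\mathbb Z_p$, so a $v_1$-self map acts on it mod $p$ by zero. By (H4) it also acts invertibly. Thus the ring vanishes mod $p$, and (2) gives $h(\Sigma\Phi_{h\mathbb T})\cong h(J)$.

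The spectra $M^{h\mathbb T}$ and $TP$ are even, $\mathrm{can}$ is injective on homotopy groups, and on $\pi_0$ the pair $(\varphi,\mathrm{can})$ is $(F,1):W(k)\to W(k)^2$ [BMS, §6]. So $\pi_{-2}J=0$ and $\pi_{-1}J\cong W(k)$. The latter surjects onto $\pi_{-1}TC(k)\cong\mathbb Z_p$, and this surjection splits. Hence $h(J)[p]$ has order $|k|$ and maps nontrivially to $h(TC(k))$.

By (H1), $\pi_*\Phi$ is $k$ in degrees $-3,-5,\dots$ and zero otherwise. So the homotopy orbit spectral sequence collapses, and
$$k\cong\pi_{-2}\overline\Phi\cong\pi_{-3}\Phi\longrightarrow\pi_{-3}\Phi_{h\mathbb T}=h(\Sigma\Phi_{h\mathbb T})\cong h(J)$$
is injective. By counting, its image is $h(J)[p]$. Now apply Lemma 3.4. ∎

### 4.3. Proof of Proposition 4.1

*Sheaves.* Let $\mathcal M=\overline{THH(\mathcal O_X)}$. It is a connective quasi-coherent $E_\infty$-algebra on $X$, with $R\Gamma(X,\mathcal M)=\overline M$. The Postnikov tower of $\overline{THH(\mathbb Z)}$ filters $\mathcal M$ by increasingly connective finite sums of shifts of $HH(\mathcal O_X/\mathbb Z_p)\otimes_{\mathbb Z_p}\mathbb F_p$. So the homotopy sheaves of $\mathcal M$ are coherent. They are killed by $p$ and $X$ is proper, so each $\pi_i\overline M$ is finite.

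Every closed point of $X$ has finite residue field of characteristic $p$. By Lemma 4.2, $\mathcal M/\mu$ has bounded derived fiber at each closed point. Taking minimal free resolutions shows that $\mathcal M/\mu$ is a perfect complex.

Put $\mathcal F=\Gamma_\mu\mathcal M$. For an affine open $U$, (H3) gives $\overline{\Phi(U)}[\mu^{-1}]=0$, and (H2) shows that $\mu$ is invertible on $\overline{THH(U)^{tC_p}}$. Therefore $\overline{\Phi(U)}\simeq R\Gamma(U,\mathcal F)$, naturally in $U$. By descent this holds for all open $U\subset X$.

*The duality map.* Let $\omega=f^!(\mathbb Z/p^\infty)$. By adjunction, $R\operatorname{Hom}(\mathcal G,\omega)=R\Gamma(X,\mathcal G)^\vee$ for every quasi-coherent complex $\mathcal G$ with $p$-power torsion homotopy sheaves. Thus $e_X$ defines a map $\mathcal F\to\Sigma^{-2}\omega$, and hence an $\mathcal M$-linear map
$$\theta:\mathcal F\to\Sigma^{-2}\mathcal Hom(\mathcal M,\omega).$$
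Here $\mathcal Hom$ is the internal Hom of quasi-coherent complexes. On global sections, $\theta$ is the map (3).

*Closed points.* Let $x$ be a closed point, with local ring $(A,\mathfrak m,k)$ of dimension $d$, and let $B$ be as in Lemma 4.2. Write $i^!=R\operatorname{Hom}(k,-)$. The Koszul complex gives $i^!\simeq\Sigma^{-d}(-\otimes_Ak)$. So $i^!\theta$ is the $B$-linear map
$$\Sigma^{-d}\Gamma_\mu B\to\Sigma^{-2}B^\vee$$
determined by the character
$$\pi_{-2}\,i^!\mathcal F\to\pi_{-2}R\Gamma_x(\mathcal F)\to\pi_{-2}\overline\Phi\xrightarrow{e_X}\mathbb Z/p^\infty .\tag{4}$$

We claim that (4) is nonzero. By Lemma 4.2, $i^!\mathcal F$ lies in degrees $\le-2$. Hence so does $R\Gamma_x(\mathcal F)=\operatorname{colim}_nR\operatorname{Hom}_A(A/\mathfrak m^n,\mathcal F_x)$. Since $i^!\mathcal F=i^!R\Gamma_x(\mathcal F)$, the first arrow of (4) identifies its source with the submodule killed by $\mathfrak m$.

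The transfer $i_*$ factors through perfect complexes supported at $x$, and so gives a map $\overline{\Phi(k)}\to R\Gamma_x(\mathcal F)$. This map is $A$-linear by the projection formula, and $\mathfrak m$ kills $\pi_*\overline{\Phi(k)}$. So its image on $\pi_{-2}$ lies in $\pi_{-2}\,i^!\mathcal F$. Since $e_X\circ i_*=e_k\ne0$ by Lemma 4.3, the claim follows. By Lemma 4.2, $i^!\theta$ is an equivalence.

*Conclusion.* The source of $\theta/\mu$ is $\mathcal M/\mu$. Its target is a shift of
$$\mathcal Hom(\mathcal M/\mu,\omega)\simeq\Sigma\,\mathcal Hom(\mathcal M/\mu,f^!\mathbb Z_p).$$
Both are bounded with coherent homotopy sheaves, since $f^!\mathbb Z_p$ is. The cofiber of $\theta/\mu$ is killed by $i^!$ at every closed point, so it vanishes by Nakayama's lemma.

Thus $\mu$ acts invertibly on the cofiber of (3). That cofiber is bounded above and $|\mu|>0$, so it is zero. ∎

## 5. Proof of Theorem B

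Write $TC=TC(X)$ and $N=N(X)$. Let $V$ be a finite $p$-local spectrum of type $2$, with Spanier–Whitehead dual $V^*$. Tensoring with $V$ kills $K(1)$-local spectra. So we have a trace
$$TC\otimes V\otimes V^*\simeq N\otimes V\otimes V^*\xrightarrow{\rm ev}N\xrightarrow{\tau_X}\mathbb I .\tag{5}$$

**Step 1. The pairing of $TC\otimes V$ with $TC\otimes V^*$ is left perfect.**

The spectrum $(M^{tC_p})^{t\mathbb T}$ is a module over $(THH(\mathbb Z)^{tC_p})^{t\mathbb T}$. By (H4), the vertical maps in (2) therefore become equivalences after tensoring with $V$ or $V^*$. By construction, (5) restricts to $\epsilon_X\circ\mathrm{ev}$ on $\Sigma\Phi_{h\mathbb T}\otimes V\otimes V^*$.

By Proposition 4.1, Lemma 2.3 applies to $P=M\otimes V$ and $Q=\Phi\otimes V^*$. Through (2), its conclusions say that the following pairings are left perfect:

* the module pairing of $M^{h\mathbb T}\otimes V$ with $J\otimes V^*$, using the trace restricted along $J\to TC$;
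* the multiplication pairing of $TP\otimes V$ with $\Sigma^{-1}TP\otimes V^*$, using the trace restricted along $\Sigma^{-1}TP\to J\to TC$.

We apply Lemma 2.2 to the pullback (1). The first item is its first hypothesis. Inclusion of the second factor in $TP\times TP$ identifies $J'=\operatorname{fib}(\Delta)$ with $\Sigma^{-1}TP$ as a $TP$-module. Under this identification, $J'\to TC$ and $\Sigma^{-1}TP\to J\to TC$ agree up to sign, since both are the Mayer–Vietoris boundary on that factor. So the second item, desuspended, is the second hypothesis. This proves Step 1.

**Step 2. Finiteness.**

Apply Step 1 to both $V$ and $V^*$. Then each of the groups $\pi_i(TC\otimes V)$ and $\pi_{-2-i}(TC\otimes V^*)$ is the character group of the other. They are $p$-groups of bounded exponent. The character group of an infinite such group has strictly larger cardinality, so both are finite.

Now let $V$ be the cofiber of a $v_1$-self map $v:\Sigma^q\mathbb S/p\to\mathbb S/p$, with $q>0$. The spectrum $TC/p$ is bounded below. Induction using the exact sequences
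$$\pi_{i-q}(TC/p)\to\pi_i(TC/p)\to\pi_i(TC\otimes V)$$
shows that its homotopy groups are finite.

**Step 3. Removing $V$.**

Let $C$ be the cofiber of $TC\to\mathbb DN$. Since $N\otimes V^*\simeq TC\otimes V^*$, Step 1 says that $C\otimes V=0$. So $v$ acts invertibly on $C/p$.

Call $Y/p$ *$v$-complete* if the limit of $\cdots\to\Sigma^qY/p\xrightarrow{v}Y/p$ vanishes. The spectrum $TC/p$ is $v$-complete because it is bounded below. For $Y=\mathbb DN$, the limit is a shift of $\mathbb D(N\otimes T)$, where $T$ is the telescope of the dual $v_1$-self map. Now $N$ is $K(1)$-acyclic, so $N\otimes T=0$ by the height one telescope theorem of Mahowald and Miller.

Hence $C/p$ is $v$-complete, and therefore zero. With Step 2, this shows that the pairing is perfect. The fiber sequence follows from Lemma 3.1. ∎

## 6. Proof of Theorem C

The definition of $L_c$ makes sense for any $S$-linear stable category, and there are natural products $L(\mathcal D)\otimes L_c(\mathcal C)\to L_c(\mathcal D\otimes_S\mathcal C)$. By the projection formula, the functor
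$$D^b_{\rm coh}(X)\to\operatorname{Fun}_S(\operatorname{Perf}X,\operatorname{Perf}S),\qquad\mathcal G\mapsto Rf_*(\mathcal G\otimes-),$$
is natural for pushforward. So the pairing defines a natural transformation
$$\delta_X:LG(X)\to\mathbb DL_c(X)$$
of covariant functors on proper $S$-schemes. Call $X$ *good* if the pairing is perfect.

**Step 1. Let $X$ be connected, regular and projective over $S$. If $p=2$, assume $X(\mathbb R)=\emptyset$. Then $X$ is good.**

Here $LG(X)=L(X)$, and (K1) applies to $X$ and to each $X_{\mathbb Q_\ell}$. Let $d=\dim X$ and
$$R\Gamma_c(X,-)=\operatorname{fib}\Big(R\Gamma(X,-)\to\prod_{\ell\mid m}R\Gamma(X_{\mathbb Q_\ell},-)\Big).$$
This is the usual $R\Gamma_c(S,Rf_*-)$, because our assumption makes the Tate cohomology at the real place vanish.

Gabber's absolute purity theorem [Fu], applied to an embedding $X\subset\mathbb P^n_S$, gives $f^!\mathbb Z/p^r(1)[2]\simeq\mathbb Z/p^r(d)[2d]$. Artin–Verdier duality on $S$ [Mi2, II §§2–3] then gives the following facts.

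* $H_c^j(X,\mathbb Z/p^\infty(n))=0$ for $j>2d+1$, and $H_c^{2d+1}(X,\mathbb Z/p^\infty(d))\cong\mathbb Z/p^\infty$.
* The finite groups $H^j(X,\mathbb Z/p(a))$ and $H_c^{2d+1-j}(X,\mathbb Z/p(d-a))$ pair perfectly into this top group by cup product.
* For each closed point $x$, the group $H_x^{2d+1}(X,\mathbb Z/p^\infty(d))$ maps isomorphically to the top group.

Filter $L/p^r$ and $L_c/p^r$ by applying the étale sheaf truncations $\tau_{\ge2a}$ on $X$ and on each $X_{\mathbb Q_\ell}$. The graded pieces are $R\Gamma(X,\mathbb Z/p^r(a))[2a]$ and $R\Gamma_c(X,\mathbb Z/p^r(a))[2a]$. The map $\delta_X/p$ is adjoint to
$$L(X)/p\otimes L_c(X)/p\to L_c(X)/p^\infty\xrightarrow{\tau_X}\Sigma^{-1}\mathbb S^\vee .$$
The first map uses the evaluation $\mathbb S/p\otimes\mathbb S/p\to\mathbb S/p^\infty$ coming from $\mathbb S/p\simeq\operatorname{Hom}(\mathbb S/p,\mathbb S/p^\infty)$, which exists also for $p=2$. It is filtered, and it is the cup product on graded pieces.

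Filtration $d+1$ of $L_c(X)/p^\infty$ lies in degrees $\ge1$. So $\tau_X$ factors through the quotient by it, and induces
$$t_X:H_c^{2d+1}(X,\mathbb Z/p^\infty(d))\to\mathbb Z/p^\infty .$$
By Lemma 2.1, it suffices to prove that $t_X$ is an isomorphism.

Let $x$ be a closed point. By dévissage, $L(x)$ is $L$ of $X$ with supports in $x$. By purity, cohomology with supports in $x$ lies in degrees $2d$ and $2d+1$. The descent spectral sequence with supports therefore gives
$$h(L(x))\cong H_x^{2d+1}(X,\mathbb Z/p^\infty(d))\cong H_c^{2d+1}(X,\mathbb Z/p^\infty(d)).$$
Under this isomorphism $t_X$ corresponds to $\tau_X\circ i_*=\tau_x$. Thus $t_X$ is an isomorphism if and only if $\tau_x$ is.

Apply this first to $S'=S$ for $p$ odd, and to $S'=\operatorname{Spec}\mathbb Z[\sqrt{-1},1/m]$ for $p=2$. Let $F$ be the completion of the function field of $S'$ at its unique place over $p$. By the Brauer exact sequence, $\mathrm{Br}_p(F)\to H^3_c(S',\mathbb Z/p^\infty(1))$ is an isomorphism. So Lemmas 3.2 and 3.3 show that $t_{S'}$ is an isomorphism.

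Hence $\tau_x$ is an isomorphism for every closed point $x$ of $S'$. By Lemma 3.3, the same holds for every finite field of characteristic not dividing $m$. Therefore $t_X$ is an isomorphism for every $X$ in this step.

**Step 2. Let $g:Y\to X$ be proper and flat, with $[Rg_*\mathcal O_Y]$ a unit in $\pi_0K(X)$. If $Y$ is good, so is $X$.**

Both $g^*$ and $g_*$ preserve perfect complexes and bounded coherent complexes. The projection formula gives
$$\delta_Y\,g^*=\mathbb D(g_*)\,\delta_X,\qquad\delta_X\,g_*=\mathbb D(g^*)\,\delta_Y .$$
It also shows that $g_*g^*$ is an equivalence on $LG(X)$ and on $L_c(X)$. So the first identity makes $\delta_X$ injective on homotopy groups, and the second makes it surjective. Finiteness holds because $LG(X)$ is a retract of $LG(Y)$.

**Step 3. Every regular projective $S$-scheme is good.**

Only $p=2$ remains. Let $Q\subset\mathbb P^2_S$ be the conic $x^2+y^2+z^2=0$, which is smooth over $S$. Then $X\times_SQ$ is regular and projective and has no real points, so it is good by Step 1. Its projection $g$ to $X$ satisfies $Rg_*\mathcal O=\mathcal O$. Apply Step 2.

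**Step 4. Every proper $S$-scheme is good.**

Let $X'\to X$ be proper and an isomorphism outside a closed subscheme $Z$, and put $Z'=Z\times_XX'$. The functor $LG$ takes this square to a pushout, by localization. So does $\mathbb DL_c$, because on $\mathbb Z[1/p]$-schemes $K/p$ agrees with homotopy K-theory mod $p$ [We], which satisfies cdh descent [Ci]. Hence if three of $X,X',Z,Z'$ are good, so is the fourth.

Induct on $\dim X$. The preceding paragraph reduces us to integral $X$. It also shows that goodness in the given dimension is invariant under proper birational maps. By Chow's lemma we may assume that $X$ is projective.

Since $p$ is invertible on $X$, Gabber's theorem (see [Te]) gives a projective alteration $Y\to X$ of degree $n$ prime to $p$, with $Y$ regular. By [RG] there is a modification $X_1\to X$ such that the strict transform $g:Y_1\to X_1$ is flat, hence finite of degree $n$. The scheme $Y$ is good by Step 3, so $Y_1$ is good.

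The class $[g_*\mathcal O]-n$ is Zariski locally zero, hence nilpotent. So $[g_*\mathcal O]$ is a unit after $p$-completion. By Step 2, $X_1$ is good, and therefore so is $X$.

Finally, the statement about $X\setminus Z$ follows from the naturality of $\delta$ and the localization sequence $LG(Z)\to LG(X)\to LG(X\setminus Z)$. ∎

## 7. Proofs of Theorem A and Corollary D

Let $X$ be proper over $\mathbb Z$, and take $m=p$. We have $TC(X)\simeq TC(X_{\mathbb Z_p})$. So (K2) and Lemma 3.1 give
$$\operatorname{fib}\big(E(X)\to TC(X)\big)\simeq L_c(X[1/p]),\qquad\operatorname{fib}\big(E(X)\to L(X)\big)\simeq N(X_{\mathbb Z_p}).\tag{6}$$
These are equivalences of $L(X)$-modules and $TC(X)$-modules respectively. They come from maps that are natural in the $\mathbb Z$-linear category $\operatorname{Perf}X$. Hence they commute with $f_*$, and $\tau_X$ restricts to the traces used in Theorems C and B.

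*Proof of Theorem A.* If $X$ is regular, so are $X[1/p]$ and $X_{\mathbb Z_p}$. Apply Lemma 2.2 to the pullback defining $E(X)$, with $A=L(X)$, $B=TC(X)$ and $V=V'=\mathbb S$. By (6), its two hypotheses follow from Theorems C and B. Those theorems also show that $E(X)/p$ has finite homotopy groups. The statement mod $n$ follows prime by prime from $(\mathbb DE)/p^r\simeq\Sigma^{-1}(E/p^r)^\vee$. ∎

*Proof of Corollary D.* The spectrum $G(X_{\mathbb F_p})$ is a module over $K(\mathbb F_p)=H\mathbb Z_p$, so $LG(X)\simeq LG(X[1/p])$. By (6) and Theorem C,
$$L_{K(1)}\operatorname{fib}\big(K(X)\to TC(X)\big)\simeq\operatorname{fib}\big(E(X)\to TC(X)\big)\simeq\mathbb DLG(X).$$
This defines the map and identifies its fiber with the fiber of $K(X)\to E(X)$.

Let $c=\max(\dim X-1,0)$. The residue fields of $X$ of characteristic different from $p$ have virtual $p$-cohomological dimension at most $\dim X+1$. Those of characteristic $p$ satisfy $\dim_k\Omega^1_k\le\dim X$. Under these bounds, [CM, Theorems 1.1 and 1.2] say that the uncompleted map $K(X)\to K^{\rm Sel}(X)$ is a $p$-local isomorphism in degrees $\ge c$.

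The fiber of that map lies $p$-locally in degrees $\le c-1$, so its $p$-completion lies in degrees $\le c$. Our map is therefore an isomorphism in degrees $\ge c+2=\max(2,\dim X+1)$. ∎

**Remark 7.1.** The trace of Lemma 3.2 is unique. The computations in that lemma give $\pi_0L(\mathbb Z[1/p])=\pi_0TC(\mathbb Z_p)=\mathbb Z_p$. The group $\pi_1L(\mathbb Q_p)=(\mathbb Q_p^\times)^\wedge_p$ is generated over $\mathbb Z_p$ by $p$ and $\mathbb Z_p^\times$, which come from the two factors of $E(\mathbb Z)$. So Mayer–Vietoris gives $\pi_0E(\mathbb Z)=\mathbb Z_p$. By Theorem A, every trace on $E(\mathbb Z)$ is $a\tau$ for some $a\in\mathbb Z_p$, and the normalization forces $a=1$.
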